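\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\fM}{\mathfrak M}
\newcommand{\Mss}{\mathfrak M^\alpha_{\rm ss}}
\newcommand{\Mstp}{\mathcal M^{\alpha,n}_{\rm stp}}
\newcommand{\HDT}{\mathit{HDT}}
\newcommand{\RG}{R\Gamma}
\newcommand{\rd}{\mathrm d}
\newcommand{\spe}{\mathrm{sp}}
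\newcommand{\ha}{\tfrac12}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{Deformation invariance of Donaldson--Thomas cohomology over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Joyce and Song proved that the generalized Donaldson--Thomas invariants of a Calabi--Yau 3-fold $X$ are constant in families. Behind these numbers lie the cohomology groups of a perverse sheaf of vanishing cycles, and these groups can jump. We show that they become constant, torsion included, after twisting by a local system which records the periods of the holomorphic Chern--Simons functional. This gives deformation-invariant abelian groups $\HDT^k$ for the oriented moduli stack of semistable sheaves in any class, and for the moduli schemes of Joyce--Song pairs. With coefficients modulo 2 no orientation has to be chosen.

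These results follow from a comparison isomorphism between neighbouring fibres of a compact family of d-critical loci. It holds with coefficients in an arbitrary local system and respects cup products. In particular, it computes the untwisted integral cohomology of each nearby fibre from the central fibre and the periods of the holomorphic volume form.
\end{abstract}

\tableofcontents

\section{Introduction}\label{s1}

By a Calabi--Yau 3-fold we mean a smooth complex projective 3-fold $X$ with a nowhere vanishing holomorphic 3-form $\Omega$. We fix an ample line bundle $\cO_X(1)$, and write $\Mss$ for the moduli stack of Gieseker semistable sheaves with Chern character $\alpha$. When $H^1(\cO_X)=0$, Joyce and Song \cite{JS} attach to $\Mss$ a rational number $\bar{DT}{}^\alpha$, and prove that it is invariant under deformations of $X$ \cite[Cor.~5.28]{JS}. Their proof uses the projective schemes $\Mstp$ of stable pairs $\cO_X(-n)\to E$, for $n\gg0$. The integers
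\begin{equation}\label{e11}
PI^{\alpha,n}=\chi\bigl(\Mstp,\nu\bigr),
\end{equation}
where $\nu$ is the Behrend function, are deformation-invariant \cite[Th.~5.25]{JS}, and they determine the $\bar{DT}{}^\alpha$ \cite[Th.~5.27]{JS}.

An oriented moduli space $M$ of this kind carries a perverse sheaf $\phi_M$, defined over $\Z$ \cite{BBDJS,BBBBJ,KL}, and \eqref{e11} is the Euler characteristic of $H^*(M,\phi_M)$. One would like the invariance theorem to hold for these groups. It does not, as Example \ref{ex2} recalls. The aim of this paper is to find the correct statement over $\Z$.

Let $\Gamma_X=\Hom(H^3(X,\Z),\Z)$, and let $\Z(\Gamma_X)$ be the group ring of $\Gamma_X$ with all elements having coprime coefficients inverted. The second Chern character of the universal sheaf gives a map $H_1(M,\Z)\to\Gamma_X$, which makes $\Z(\Gamma_X)$ into a local system on $M$. We define finitely generated abelian groups $\HDT^k(M)$, up to isomorphism, by
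\[
H^k\bigl(M,\phi_M\otimes\Z(\Gamma_X)\bigr)\cong\HDT^k(M)\otimes\Z(\Gamma_X).
\]
We prove the following.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item The groups $\HDT^k(\Mss)$ and $\HDT^k(\Mstp)$ are invariant under deformations of $X$ along which the orientation varies continuously. There is no condition on $\alpha$, on $\cO_X(1)$ or on $H^1(\cO_X)$.
\item The Euler characteristic of $\HDT^*(\Mstp)$ is $PI^{\alpha,n}$, so the invariance theorem of Joyce and Song follows.
\item The corresponding Betti numbers modulo 2 are independent of the orientation. They depend only on the deformation class of $(X,\cO_X(1),\alpha)$, and on $n$ in the case of pairs.
\item The untwisted groups $H^k(M_t,\phi_{M_t})$ of a small deformation $X_t$ are determined by $(M,\phi_M)$, the map $H_1(M,\Z)\to\Gamma_X$ and the periods of $\Omega_t$.
\end{itemize}

Section \ref{s2} contains background. The results are stated in \S\ref{s3} and illustrated in \S\ref{s4}, and \S\S\ref{s5}--\ref{s6} give the proofs.

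\subsection{Sketch of the method}

If $M_t$ were the zero locus of a closed holomorphic 1-form on a fixed manifold, the results would follow from Morse--Novikov theory. But $M_t$ is a critical locus only locally, and averaging the local functions by a partition of unity creates degenerate directions. We repair these by adding a quadratic form which is allowed to become infinite, that is, a Lagrangian subspace. The admissible Lagrangians form a contractible space, so they can be chosen globally. The price is that the result is no longer a function, but a sheaf $\cG_t$ on a fixed manifold. Its vanishing cycles are $\phi_{M_t}$.

We cut $\cG_t$ down to a compactly supported sheaf whose cohomology does not depend on $t$, and compute this cohomology by microlocal Morse theory. Since the Morse function is complex-valued, the contributions of different critical values can be separated by their imaginary parts. So the Morse spectral sequence degenerates with any coefficients.

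\subsection{Relation to earlier work}

The sheaf $\phi_M$ was asked for in \cite[Question 5.7]{JS}. It was constructed by Brav, Bussi, Dupont, Joyce and Szendr\H oi \cite{BBDJS} and by Kiem and Li \cite{KL}, and for stacks by Ben-Bassat, Brav, Bussi and Joyce \cite{BBBBJ}. For fixed $X$ and rational coefficients much is now known about it, including the Hall product of Kinjo, Park and Safronov \cite{KPS} and the integrality theorem of Bu, Davison, Ib\'a\~nez N\'u\~nez, Kinjo and P\u adurariu \cite{BDIKP}.

The closest work on families is that of Khan, Kinjo, Park and Safronov \cite{KKPS}, who construct a relative version of $\phi_M$ for \emph{exact} $(-1)$-shifted symplectic families. Families of moduli spaces of sheaves need not be exact. Our period class $\theta_t$ measures this failure, and Theorem \ref{t1}(a) shows that it is the only cause of jumping.

We use several ideas from elsewhere.
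\begin{itemize}
\setlength{\itemsep}{0pt}
\item Donaldson and Segal \cite{DS} proposed a vector bundle over the moduli space of $X$ refining the Donaldson--Thomas invariant, with coefficients weighted by periods.
\item The local-to-global argument for closed 1-forms goes back to Novikov \cite{No}, and the splitting along rays to Pham \cite{Ph}. Kontsevich and Soibelman \cite{KoSo} develop these for holomorphic 1-forms on manifolds.
\item Our sheaf $\cG$ is a topological form of the geometric Weil representation, for which see Lafforgue and Lysenko \cite{LL}. It is written in Tamarkin's formalism \cite{Ta}, and plays the part of the twisted generating functions of Abouzaid, Courte, Guillermou and Kragh \cite{ACGK}.
\item Smooth families of holomorphic critical charts appear in \cite{KL}.
\end{itemize}

We refine the deformation invariance in \cite{JS}, but not the wall-crossing formula. We also do not claim that our isomorphisms are independent of the choices made in their construction.

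\section{Background material}\label{s2}

Sheaves are complexes of sheaves of abelian groups in the analytic topology, and tensor products are derived.

\subsection{d-critical loci and vanishing cycles}

For a complex-valued function $f$ on a manifold $U$ which vanishes on a subset $M$, write $\phi_f=\RG_{\Re f\ge0}(\Z_U)|_M$. We use Joyce's notion of d-critical locus \cite{Jo}. The next theorem collects results of \cite[Th.~2.28]{Jo}, \cite[Th.~6.9]{BBDJS}, \cite[Th.s 3.18 \& 4.8]{BBBBJ} and \cite{JU}.

\begin{thm}\label{bg}
Let $M$ be a complex analytic d-critical locus.

{\bf(a)} There is a line bundle $K_M$ on $M^{\rm red}$, with an isomorphism $\iota_f:K_M\cong K_U^{2}$ on each critical chart $(U,f)$. If $(U,f')$ is another chart with $f'=f+\ha Q(\rd f,\rd f)$, then $\iota_{f'}=\det(1+Q\Hess f)\,\iota_f$. Adding squares of new coordinates to $f$ changes $\iota_f$ only by a constant.

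{\bf(b)} An \emph{orientation} is a square root of $K_M$. Given one, let $o_f$ be the $\Z/2$-torsor of square roots of $\iota_f$. There is a perverse sheaf $\phi_M$ over $\Z$ with isomorphisms $\phi_M\cong\phi_f[\dim U]\otimes o_f$ on all critical charts. These are compatible with every isomorphism of charts which is the identity on $M$. The pointwise Euler characteristic of $\phi_M$ is the Behrend function.

{\bf(c)} The moduli stack $\fM$ of coherent sheaves on a Calabi--Yau $3$-fold is an orientable d-critical stack. An orientation gives a perverse sheaf $\phi_\fM$. If $q:M\to\fM$ is smooth of relative dimension $d$, then $M$ is an oriented d-critical locus and $\phi_M\cong q^*\phi_\fM[d]$.
\end{thm}

\subsection{Families of d-critical loci}

\begin{dfn}\label{fam}
Let $P$ be a complex manifold and $B$ a ball about $0$ in a complex vector space. Let $M\subset P\times B$ be a closed analytic subspace, proper over $B$, with ideal $I$ and fibres $M_t$. We take $\rd$ and $\Hess$ in the $P$ directions. A \emph{chart} is a holomorphic function $f$ on an open set of $P\times B$ such that the components of $\rd f$ generate $I$.

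We call $M$ a \emph{family of d-critical loci} if we are given charts $f_i$ on open sets $U_i$ covering $M$, and a \v Cech cocycle $c_{ij}$ on $M$ with values in the constant sheaf with fibre $\cO(B)$, such that
\begin{equation}\label{e21}
q_{ij}:=f_j-f_i+c_{ij}\in I^2 .
\end{equation}
Each $f_i$ is locally constant on $M_t$. Subtracting these constants gives critical charts for a d-critical structure on $M_t$.

The \emph{period class} is $\theta_t=[c_{ij}(t)]\in H^1(M_0,\C)$. For small $t$, the fibre $M_t$ lies in a neighbourhood of $M_0$ in $P$ which deformation retracts onto $M_0$. This gives a map $\spe:M_t\to M_0$. Restricting \eqref{e21} to $M_t$ shows that
\begin{equation}\label{e22}
\spe^*\theta_t=0 .
\end{equation}

Write $q_{ij}=\ha Q_{ij}(\rd f_i,\rd f_i)$ locally. By Theorem \ref{bg}(a), the functions $\det(1+Q_{ij}\Hess f_i)$ glue copies of $K_P^2$ to a line bundle $K_{M/B}$ on $M^{\rm red}$ which restricts to $K_{M_t}$ on each fibre. We call orientations of the $M_t$ \emph{continuous} if they are the restrictions of one square root of $K_{M/B}$, and we then write $\phi_t=\phi_{M_t}$. As $M\to B$ is proper, every orientation of $M_0$ extends continuously to small $t$, with a unique germ.
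\end{dfn}

\begin{lem}\label{chart}
Let $f$ be a chart, $f'=f+\ha Q(\rd f,\rd f)$ and $x\in M$. If $\Hess f'$ and $\Hess f$ have the same kernel at $x$, then $f'$ is a chart near $x$.
\end{lem}

\begin{proof}
Put $H=\Hess f$. At $x$ we have $\Hess f'=H(1+QH)$. If $(1+QH)w=0$ then $Hw=0$ by hypothesis, so $w=0$. Thus $1+QH$ and its transpose are invertible at $x$. Since $\rd f'\equiv(1+HQ)\,\rd f$ modulo $I^2$, Nakayama's lemma applies.
\end{proof}

\subsection{Microsupport}

We need four properties of the microsupport $\MS(\cF)\subset T^*Y$ of a sheaf on a real manifold $Y$. The first three are in Kashiwara and Schapira \cite[\S\S5.1--5.4]{KaSc}. The fourth is due to Tamarkin \cite{Ta}; see also \cite[Th.~1.16]{GS}.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[(S1)] Let $\Sigma\subset Y$ be defined by equations and inequalities, such that those which are equalities at $y$ have independent differentials. Then these differentials span a space containing $\MS(\Z_\Sigma)\cap T_y^*Y$.
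\item[(S2)] If $g$ is proper on the support of $\cF$, every covector in $\MS(Rg_*\cF)$ pulls back to $\MS(\cF)$ at some point of the fibre. If $\MS(\cF)\cap-\MS(\cF')$ lies in the zero section, then $\MS(\cF\otimes\cF')\subset\MS(\cF)+\MS(\cF')$.
\item[(S3)] If $\rd\psi(y)\notin\MS(\cF)$ then $\RG_{\psi\ge\psi(y)}(\cF)_y=0$. If $\psi$ is proper on the support of $\cF$, and $\rd\psi\notin\MS(\cF)$ wherever $b\le\psi<b'$, then $\RG(\{\psi<b'\},\cF)\cong\RG(\{\psi<b\},\cF)$.
\item[(S4)] Let $\pi:Y\times\R^k\to Y$ be the projection. If $(y;\zeta)\in\MS(R\pi_!\cF)$, there are $(y_j,u_j;\zeta_j,\upsilon_j)\in\MS(\cF)$ with $(y_j;\zeta_j)\to(y;\zeta)$ and $\upsilon_j\to0$.
\end{itemize}

\section{Statements of main results}\label{s3}

\subsection{Comparing neighbouring fibres}

For a local system $\cA$ on $M_0$ and $\xi\in H^1(M_0,\Z)$, let $\cA((z))_\xi$ be the local system of formal Laurent series with coefficients in $\cA$, with the monodromy along a loop $\gamma$ multiplied by $z^{\xi(\gamma)}$. The next theorem is proved in \S\ref{s5}.

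\begin{thm}\label{t1}
Let $M\to B$ be a family of d-critical loci with continuous orientations. For all sufficiently small $t$, and every local system $\cA$ of abelian groups on $M_0$, the following hold.

{\bf(a)} If $\theta_t=0$, there is an isomorphism
\[
H^*(M_0,\phi_0\otimes\cA)\cong H^*(M_t,\phi_t\otimes\spe^*\cA).
\]

{\bf(b)} In general there is a class $\xi\in H^1(M_0,\Z)$, independent of $\cA$ and vanishing on the kernel of $\theta_t:H_1(M_0,\Z)\to\C$, and an isomorphism
\[
H^*\bigl(M_0,\phi_0\otimes\cA((z))_\xi\bigr)\cong H^*(M_t,\phi_t\otimes\spe^*\cA)((z)).
\]
We may replace $\xi$ by any positive multiple. If $\cA$ is a local system of $R$-modules, the isomorphism is $R((z))$-linear.

These isomorphisms are natural in $\cA$ and commute with cup product by $H^*(M_0,\Z)$.
\end{thm}

\begin{dfn}
Let $\Gamma$ be a free abelian group of finite rank. Let $\Z(\Gamma)$ be the localization of $\Z[\Gamma]$ at the elements which are divisible by no prime number. It is a unique factorization domain whose only primes are the prime numbers, so it is a principal ideal domain. Hence every finitely generated $\Z(\Gamma)$-module is isomorphic to $A\otimes\Z(\Gamma)$, for a finitely generated abelian group $A$ which is unique up to isomorphism. A homomorphism $H_1(M_0,\Z)\to\Gamma$ makes $\Z(\Gamma)$ into a local system on $M_0$.
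\end{dfn}

\begin{cor}\label{c1}
In Theorem \ref{t1}, suppose that $\theta_t$ factors through a homomorphism $H_1(M_0,\Z)\to\Gamma$. Then for all $k$ there is an isomorphism of $\Z(\Gamma)$-modules
\[
H^k\bigl(M_0,\phi_0\otimes\Z(\Gamma)\bigr)\cong H^k\bigl(M_t,\phi_t\otimes\spe^*\Z(\Gamma)\bigr).
\]
\end{cor}

\begin{proof}
Replacing $\xi$ by a multiple, we may assume it comes from a homomorphism $\xi:\Gamma\to\Z$. Take $\cA=R=\Z[\Gamma]$, and let $C_0,C_t$ be the perfect complexes of $R$-modules computing the cohomology of the two fibres with these coefficients. Theorem \ref{t1}(b) identifies the cohomology of the base change of $C_0$ along $R\to R((z))$, $\gamma\mapsto\gamma z^{\xi(\gamma)}$, with that of the base change of $C_t$ along the inclusion.

For a prime $p$, the localization of $R((z))$ at $(p)$ is a discrete valuation ring with uniformizer $p$. Both maps $R\to R((z))$ are injective modulo $p$, so they extend to flat maps from $\Z(\Gamma)$ to this localization. Thus the two modules in the statement have the same rank, and the same $p$-primary elementary divisors for every $p$.
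\end{proof}

\subsection{The groups $\HDT^k$ and their deformation invariance}

\begin{dfn}\label{hdt}
Let $X$ be a Calabi--Yau 3-fold. Let $M$ be either $\Mss$ or a projective scheme with a smooth morphism to $\fM$. Examples of the second kind are $\Mstp$ and projective fine moduli schemes of stable sheaves. With $\mathbb E$ the universal sheaf on $X\times M$, define
\[
\mu:H_1(M,\Z)\longrightarrow\Gamma_X,\qquad \mu(\gamma)(x)=\int_{X\times\gamma}2\,\mathrm{ch}_2(\mathbb E)\cup x .
\]
Given an orientation of $M$, let $\HDT^k(M)$ be the finitely generated abelian group with
\[
H^k\bigl(M,\phi_M\otimes\Z(\Gamma_X)\bigr)\cong\HDT^k(M)\otimes\Z(\Gamma_X).
\]
For $\Mss$, finite generation follows from \eqref{e61} below.
\end{dfn}

Now let $\cX\to B$ be a polarized family of Calabi--Yau 3-folds $(X_t,\Omega_t)$ over a smooth variety, and let $\fM$ be its relative moduli stack of coherent sheaves. On a small ball about a point $0\in B$ we identify $\Gamma_{X_t}$ with $\Gamma_{X_0}$. Evaluation on $[\Omega_t]$ gives a map $\varpi_t:\Gamma_{X_0}\to\C$, whose image $\Pi_t$ is the group of periods of $\Omega_t$. The next two theorems are proved in \S\ref{s6}.

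\begin{thm}\label{t2}
Let $M$ be a projective $B$-scheme with a smooth morphism to $\fM$. Over a small ball about $0$, it is a family of d-critical loci, whose fibres have the d-critical structures of Theorem \ref{bg}(c). Its period class $\theta_t$ is a nonzero constant multiple of $\varpi_t\circ\mu$.
\end{thm}

So we may speak of continuous orientations of the fibres of $M$, over any open subset of $B(\C)$. In \S\ref{s62} we approximate $\Mss$ by projective $B$-schemes $M^{(e)}$, smooth over $\Mss$. We call orientations of the fibres of $\Mss$ continuous if they induce continuous orientations on each $M^{(e)}$. Here is our main result.

\begin{thm}\label{t3}
Let $M$ be the relative stack $\Mss$, for any locally constant class $\alpha$, or a projective $B$-scheme smooth over $\fM$, such as $\Mstp$. Suppose the fibres $M_t$ are continuously oriented over a connected open set $B'\subset B(\C)$, and fix $k\in\Z$.

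{\bf(a)} The abelian groups $\HDT^k(M_t)$ for $t\in B'$ are all isomorphic.

{\bf(b)} If $0\in B'$, then for all $t$ sufficiently near $0$ we have
\[
H^k(M_t,\phi_t)\otimes\Z(\Pi_t)\cong H^k\bigl(M_0,\phi_0\otimes\Z(\Pi_t)\bigr),
\]
where the local system on the right has monodromy $\varpi_t\circ\mu$. This determines the abelian group $H^k(M_t,\phi_t)$.
\end{thm}

Let $\mathbb F_2(\Gamma_X)$ be the field $\Z(\Gamma_X)/2$. Reducing modulo 2 removes the orientation from the statement altogether.

\begin{cor}\label{c2}
For $M$ as in Definition \ref{hdt}, the numbers
\[
\dim H^k\bigl(M,\phi_M\otimes\mathbb F_2(\Gamma_X)\bigr)
\]
do not depend on the orientation. They are constant in every family as in Theorem \ref{t3} with $B$ connected, with no hypothesis on orientations.
\end{cor}

\begin{proof}
Changing the orientation twists $\phi_M$ by a local system with monodromy $\pm1$, which is trivial modulo 2. The number in question is $\dim\HDT^k/2+\dim\HDT^{k+1}[2]$. For projective $M$, an orientation of any fibre extends to nearby fibres, so the number is locally constant by Theorem \ref{t3}(a). The case of $\Mss$ follows from \eqref{e61}.
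\end{proof}

\begin{rem}
Twisting by a rank one local system does not alter Euler characteristics. So by Theorem \ref{bg}(b),
\[
\textstyle\sum_k(-1)^k\operatorname{rank}\HDT^k(\Mstp)=PI^{\alpha,n}.
\]
Together with \cite[Th.~5.27]{JS}, Theorem \ref{t3}(a) therefore implies the deformation invariance of $\bar{DT}{}^\alpha$.
\end{rem}

\section{Examples and applications}\label{s4}

\begin{ex}
Suppose $H^1(\cO_X)=0$, and let $M=X$ be the moduli scheme of skyscraper sheaves, oriented by $K_X$. Then $\phi_M=\Z[3]$ and $\mu=0$, so $\HDT^k(M)=H^{k+3}(X,\Z)$. If $X$ is a free quotient of a quintic by $\Z/5$, then $\HDT^{-1}(M)$ has 5-torsion. Thus the groups contain more information than their ranks.
\end{ex}

\begin{ex}\label{ex2}
Let $\beta$ be a general holomorphic 1-form on a curve $C$ of genus $g\ge1$, and let $M_t$ be the zero scheme of $t\beta$. The untwisted groups are $\Z,\Z^{2g},\Z$ in degrees $-1,0,1$ for $t=0$, and $\Z^{2g-2}$ in degree 0 for $t\ne0$. The twisted cohomology of $M_0$ is free of rank $2g-2$ in degree 0, as Corollary \ref{c1} requires.

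The same jump occurs for Calabi--Yau 3-folds which contain a surface ruled over $C$, and have a deformation in which only $2g-2$ rigid fibres survive \cite{KMP}. So the twist in Theorem \ref{t3}(a) cannot be omitted.
\end{ex}

\begin{ex}
Let $M$ be the moduli scheme of structure sheaves of lines on any smooth quintic. It may be nonreduced and of positive dimension, as for the Fermat quintic. For a general small deformation it consists of 2875 reduced points. Hence, for every orientation, $\HDT^*(M)$ is $\Z^{2875}$, concentrated in degree 0.
\end{ex}

\begin{rem}
If $\varpi_t$ is injective, then $\mu=0$ on $M_t$ by \eqref{e22}, so $\HDT^k(M_t)=H^k(M_t,\phi_t)$. In a family with such members, Theorem \ref{t3}(a) computes their ordinary integral Donaldson--Thomas cohomology on any member at all.
\end{rem}

\begin{quest}
Do the canonical orientations of Joyce and Upmeier \cite{JU} vary continuously in our sense? Does Theorem \ref{t3} hold for all $(-1)$-shifted symplectic stacks with proper good moduli spaces?
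\end{quest}

\section{The proof of Theorem \ref{t1}}\label{s5}

We work on a neighbourhood $P^\circ$ of $M_0$ in $P$ which deformation retracts onto $M_0$, and regard $\cA$ as a local system on $P^\circ$. We shrink $P^\circ$ and $B$ when necessary.

We take all auxiliary smooth functions to be definable in the o-minimal structure $\R_{\rm an,exp}$ \cite{DM}. This is possible as that structure contains smooth partitions of unity. The sheaves $\cG$ and $\cK$ below are then constructible with respect to finite triangulations of compact definable sets.

\subsection{Local generating functions}\label{s51}

We may assume the cover is finite, and that each $U_i$ is the product of $B$ with a coordinate domain in $P$. Adding locally constant functions, we may also assume that $f_i=0$ on $M_0$ and $c_{ij}(0)=0$. Take a partition of unity $\rho_j$ on $P^\circ$ subordinate to the cover, and put
\[
F=\sum_j\rho_jf_j,\qquad h_i=\sum_j\rho_jc_{ij},\qquad s=(\rho_j\,\rd f_j)_j .
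\]
Using the coordinates, we regard $s$ as a smooth map from $P^\circ\times B$ to a vector space $V=\C^m$. On $U_i$ we have
\begin{equation}\label{e51}
F+h_i=f_i+\textstyle\sum_j\rho_jq_{ij}.
\end{equation}
Since $h_i-h_j=c_{ij}$, the forms $\rd h_i$ glue to a closed complex 1-form $\eta_t$ on $P^\circ$. Its class is $\pm\theta_t$, and $\eta_0=0$.

At $x\in M_0$, the derivative $\rd s:T_xP\to V$ is complex linear, with kernel $T_xM_0$. The Hessian $H'$ of \eqref{e51} is complex bilinear. Define
\[
L_x=\bigl\{(\rd s(w),v)\in V\oplus V^*:H'w+\rd s^{\mathsf T}v=0\bigr\}.
\]

\begin{lem}
The $L_x$ are complex Lagrangian subspaces of $V\oplus V^*$ which depend continuously on $x\in M_0$.
\end{lem}

\begin{proof}
They are isotropic because $H'$ is symmetric. Near a point where $\rho_i\ne0$, write $s=\beta\,\rd f_i$ with $\beta$ an injective smooth matrix. Put $H=\Hess f_i$. Along $M_0$ we have $\rd s=\beta H$ and $H'=H+HQH$, with $Q$ continuous. The equation for $L_x$ says that $(1+QH)w+\beta^{\mathsf T}v$ lies in $\Ker H$. Changing $w$ by an element of $\Ker H$, we can make it zero.

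The pairs $(w,v)$ with $(1+QH)w+\beta^{\mathsf T}v=0$ form a vector bundle of rank $m$, since $\beta^{\mathsf T}$ is surjective. The map $(w,v)\mapsto(\beta Hw,v)$ is injective on this bundle, and has image $L_x$.
\end{proof}

The Hermitian complement of $L_x$ is again a complex Lagrangian. Extending and approximating it, we obtain a smooth family of complex Lagrangians $\Lambda_x$, for $x\in P^\circ$, with $\Lambda_x\cap L_x=0$ for $x\in M_0$.

Cover $P^\circ$ by finitely many open sets $W_a$, on each of which $\Lambda_x$ is transverse to the graph of a constant symmetric map $S_a:V^*\to V$. On $W_a$ we have
\[
\Lambda_x=\{(u+S_aQ_au,\;Q_au):u\in V\}
\]
for a unique symmetric map $Q_a:V\to V^*$, which depends holomorphically on $\Lambda_x$. Write $y=(x,v,u)$ for points of $W_a\times V^*\times V$, and put
\begin{equation}\label{e52}
F_a(y,t)=F(x,t)+\langle s(x,t)-u,v\rangle+\ha Q_a(u,u)-\ha S_a(v,v).
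\end{equation}
We embed $M$ in this space by $u=v=0$, with ideal $J=(I,u,v)$.

The function $F_a+h_i$ fails to be holomorphic only through $\rho_j(x)$ and $\Lambda_x$. Near a given point of $M_0$, regard these as independent complex parameters $\omega=(\rho_j,\Lambda)$. Here $\sum\rho_j=1$, and we keep only those $j$ for which the point lies in the support of $\rho_j$. Then \eqref{e51} and \eqref{e52} define a holomorphic function $G(y,t;\omega)$ with
\begin{equation}\label{e53}
F_a+h_i=G\bigl(y,t;\omega(x)\bigr),\qquad G-f_i\in J^2 .
\end{equation}
Changing $i$ changes $G$ by a function of $t$ alone.

\begin{lem}\label{l52}
{\bf(a)} Near $(x,0,0,0;\omega(x))$, for $x\in M_0$, the derivatives $\partial G/\partial y$ generate $J$.

{\bf(b)} For $(y,t)$ in a neighbourhood of $M_0$ and $\sigma\in\C\setminus0$, the real $1$-form $\Re\sigma(\rd F_a+\eta_t)$ vanishes at $y$ if and only if $y\in M_t$.
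\end{lem}

\begin{proof}
A vector $(w,v,u)$ is in the kernel of $\Hess G$ if and only if
\[
v=Q_au,\qquad \rd s(w)=u+S_av,\qquad H'w+\rd s^{\mathsf T}v=0 .
\]
Then $(\rd s(w),v)\in\Lambda_x\cap L_x=0$, so $u=v=0$ and $w\in T_xM_0$. Part (a) follows from Lemma \ref{chart}, applied to the chart $f_i+\ha\sum u_k^2+\ha\sum v_k^2$.

By \eqref{e53} we have $\partial G/\partial\omega\in J^2$. So $\rd F_a+\eta_t$ is the $(1,0)$-form $\rd_yG$ plus an error which is $O(|\rd_yG|^2)$, by (a). This gives (b).
\end{proof}

\subsection{Gluing the sheaf $\cG$}

Let $\tau$ be a new complex coordinate, and let $\pi$ be the projection which forgets $u$. Put
\[
\Sigma_a=\{(y,t,\tau):\tau-F_a(y,t)\in[0,\infty)\},\qquad \cG_a=R\pi_!\Z_{\Sigma_a}[\dim P+2m].
\]
Thus $\cG_a$ is a sheaf on $W_a\times B\times V^*\times\C$. The torsors $o_G$ of Theorem \ref{bg}(b), taken at $\omega=\omega(x)$, form a $\Z/2$-torsor $o_a$ on the part of $M$ over $W_a$. This uses Theorem \ref{bg}(a) and the continuity of the orientations.

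\begin{prop}
The $o_a$ extend to the $W_a$, and the $\cG_a\otimes o_a$ glue to a sheaf $\cG$ on $P^\circ\times B\times V^*\times\C$.
\end{prop}

\begin{proof}
{\bf Step 1.} We show that over any open $W\subset W_a$,
\begin{equation}\label{e54}
R\Hom(\cG_a,\cG_a)=\RG(W,\Z).
\end{equation}
Consider the Fourier functor which pulls a sheaf back from $(u,\tau)$ to $(u,v,\tau)$, and pushes it forward with compact supports to $(v,\tau-\langle u,v\rangle)$. It preserves the category of sheaves whose compactly supported direct image along the $\tau$-line is zero.

It is an equivalence on this category. Indeed, its composite with the opposite Fourier functor has a kernel which is a shifted skyscraper sheaf at $\tau=0$ along the diagonal of $V\times V$, and is constant in $\tau$ off the diagonal. The constant part acts as zero on the category.

Let $\Sigma=\{\tau-\ha Q_a(u,u)\in[0,\infty)\}$. The sheaf $\Z_\Sigma$ lies in the category, since $[0,\infty)$ has no compactly supported cohomology. Up to a shift and a translation in $\tau$, its transform is $\cG_a$. So the left side of \eqref{e54} is $\RG(\Sigma,\Z)=\RG(W,\Z)$.

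\smallskip\noindent{\bf Step 2.} On $W_a\cap W_b$ put $T=S_a-S_b$. Then $1+TQ_a$ is invertible and $Q_b=Q_a(1+TQ_a)^{-1}$. Locally, choose a branch of $\sqrt{1+\lambda}$ near the spectrum of $TQ_a$, equal to 1 at $\lambda=0$. Put
\[
g=\sqrt{1+TQ_a},\qquad g'=T+\kappa(TQ_a)\,T,\qquad\text{where }\kappa(\lambda)=\frac{1-\sqrt{1+\lambda}}{\lambda}.
\]
We claim that
\begin{equation}\label{e55}
F_b(x,v,gu+g'v,t)=F_a(x,v,u,t).
\end{equation}
This is a holomorphic identity in $Q_a$, so we may assume that $Q_a$ is invertible. Then $Q_a^{-1}+S_a=Q_b^{-1}+S_b$, and
\[
F_a=F+\langle s,v\rangle-\ha(Q_a^{-1}+S_a)(v,v)+\ha Q_a(u-Q_a^{-1}v,u-Q_a^{-1}v).
\]
Also $g^{\mathsf T}Q_bg=Q_a$ and $gu+g'v-Q_b^{-1}v=g(u-Q_a^{-1}v)$. This proves \eqref{e55}. We obtain local isomorphisms $\cG_a\cong\cG_b$, and also $o_a\cong o_b$ over $M$.

\smallskip\noindent{\bf Step 3.} Suppose an invertible substitution $u\mapsto gu+g'v$ preserves $F_a$. Comparing coefficients gives $g^{\mathsf T}Q_ag=Q_a$ and $g-1=g'^{\mathsf T}Q_ag$. So $g$ is the identity on $\Ker Q_a$ and is orthogonal on $V/\Ker Q_a$. In particular $\det g=\pm1$.

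By \eqref{e54}, the substitution acts on $\cG_a$ by a locally constant sign. We compute this on the stalk at $v=0$, $\tau=F$, which up to shift is
\[
H^*_c\bigl(\{u:Q_a(u,u)\in(-\infty,0]\},\Z\bigr).
\]
If $Q_a$ has rank $r>0$, this set is the product of $\Ker Q_a$ with the cone on a disc bundle over $S^{r-1}$. So the group is $\Z$, and $\mathrm O(r,\C)$ acts on it by the determinant. The case $r=0$ is trivial. Thus the substitution acts on $\cG_a$ by $\det g$. It acts on $o_a$ by its Jacobian, which is also $\det g$.

\smallskip\noindent{\bf Step 4.} Steps 2 and 3 identify $o_a\otimes o_b$ with the torsor of square roots of $\det(1+TQ_a)$, compatibly on triple overlaps. So the $o_a$ trivialize, over $M$, a $\Z/2$-gerbe defined on $P^\circ$. A trivialization over $M_0$ extends to a neighbourhood, with a unique germ. After shrinking $P^\circ$ and $B$, we may therefore regard $o_a$ as a torsor on $W_a$.

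By Step 3, the local isomorphisms $\cG_a\otimes o_a\cong\cG_b\otimes o_b$ are independent of the choice of substitution, and satisfy the cocycle condition. By \eqref{e54} there are no negative Ext groups, so the mapping spaces between these objects are discrete. No higher compatibilities are needed, and descent for the $\infty$-category of sheaves gives $\cG$.
\end{proof}

\subsection{The vanishing cycles of $\cG_t$}

Fix a small $t$, and embed $M_t$ in $P^\circ\times V^*\times\C$ by $v=0$, $\tau=F$. By \eqref{e51}, the form $\eta_t$ has a unique primitive $h$ near $M_t$ with $F+h=0$ on $M_t$.

\begin{prop}\label{p54}
We have $\RG_{\Re(\tau+h)\ge0}(\cG_t)|_{M_t}\cong\phi_t$.
\end{prop}

\begin{proof}
Write $Z=\{\Re(\tau+h)\ge0\}$, and let $\cF$ be the restriction of $\Z_{\Sigma_a}$ to the given $t$.

\smallskip\noindent{\bf Step 1.} The natural map $R\pi_!\RG_Z\cF\to\RG_ZR\pi_!\cF$ is an isomorphism over $M_t$. This holds for the part of $\cF$ on $\{|u|\le1\}$, as $\pi$ is proper there.

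For the part on $\{|u|>1\}$, use (S1). A covector in its microsupport with $\tau$-component $\Re(\sigma\,\rd\tau)$ has $v$-component $-\Re\sigma\langle s-u-S_av,\rd v\rangle$, with $|u|\ge1$. Over $M_t$ we have $s=v=0$, so such covectors cannot converge there to $\rd\Re(\tau+h)$. By (S3) and (S4), both sides vanish for this part.

The same formula shows that over $M_t$, the sheaf $\RG_Z\cF$ is supported on $u=0$. Now $\Sigma_a$ is the product of the $y$-space with $[0,\infty)$, and contracting the second factor preserves the complement of $Z$. Hence
\begin{equation}\label{e56}
\RG_Z(\cG_{a,t})|_{M_t}\cong\phi_{F_a+h}[\dim P+2m].
\end{equation}
This is natural for the substitutions \eqref{e55}.

\smallskip\noindent{\bf Step 2.} We compare $F_a+h$ with holomorphic charts. Subtract a constant from $G$ so that it vanishes on $M_t$. By \eqref{e53} and Lemma \ref{l52}(a), each $G_\omega=G(\,\cdot\,,t;\omega)$ is a critical chart for $M_t$.

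Each derivative $\partial G/\partial\omega_k$ lies in $J^2$. So it is the derivative of $G$ along a holomorphic vector field in the $y$ directions with coefficients in $J$. Integrate these vector fields, one coordinate $\omega_k$ at a time. Locally this gives biholomorphisms $\Psi_\omega$ of the $y$-space, equal to the identity on $M_t$, with $G_\omega\circ\Psi_\omega=G_{\omega_0}$.

Let $p$ be the projection of the critical locus of $G$ in $(y,\omega)$-space to $M_t$. We deduce an isomorphism
\begin{equation}\label{e57}
\phi_G[\dim P+2m]\otimes o_G\cong p^*\phi_t .
\end{equation}
As the $\Psi_\omega$ are isomorphisms of critical charts, \eqref{e57} restricts on every slice $\omega=\text{constant}$ to the isomorphism of Theorem \ref{bg}(b). This property characterizes \eqref{e57}, since morphisms between sheaves pulled back by $p$ are locally determined by one slice.

The smooth map $y\mapsto\Psi_{\omega(x)}^{-1}(y)$ is a local diffeomorphism near $M_t$, because $\partial\Psi/\partial\omega=0$ on $M_t$. So in the product decomposition given by $\Psi$, the graph $\omega=\omega(x)$ is still a graph over the $y$-space. Hence restriction to it is an isomorphism from $\phi_G$ to $\phi_{F_a+h}$, and \eqref{e57} gives
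\begin{equation}\label{e58}
\phi_{F_a+h}[\dim P+2m]\otimes o_a\cong\phi_t .
\end{equation}

By its characterization, \eqref{e57} is compatible with setting some parameters $\rho_j$ to zero. It is also compatible with the substitutions \eqref{e55}, as these depend holomorphically on $\omega$ and are isomorphisms of critical charts on each slice. So the local isomorphisms given by \eqref{e56} and \eqref{e58} agree on overlaps. Morphisms of perverse sheaves glue, and the proposition follows.
\end{proof}

\subsection{Cutting down to compact support}

Fix compact subsets of the $W_a$ which cover a neighbourhood of $M_0$. From now on we use $F_a$ only over these subsets. Put $r(x)=|s(x,0)|^2$, and for small $\epsilon_1,\epsilon_2>0$ consider the compact set
\[
N=\{r\le\epsilon_1\}\times\{|v|^2\le\epsilon_2\}\subset P^\circ\times V^* .
\]
At a zero of $\Re(\sigma\,\rd F_a)$ with $\sigma\ne0$, we have $u=s-S_av$, which is small over $N$. So by Lemma \ref{l52}(b) we may assume that for $t=0$, all such zeros over a neighbourhood of $N$ lie in $M_0$. In particular, $\{F_a(\,\cdot\,,0)=0\}\setminus M_0$ is a manifold there.

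By Sard's theorem we choose $\epsilon_1$, $\epsilon_2$ and $(\epsilon_1,\epsilon_2)$ to be regular values of $r$, $|v|^2$ and $(r,|v|^2)$ on these manifolds. We also take $\epsilon_1$ to be a regular value of $r$ on $P^\circ$.

For $|\sigma|=1$ and a real covector $\zeta\in T_x^*P$, consider the equation
\begin{equation}\label{e59}
\zeta+\Re(\sigma\,\rd F_a)=\lambda_1\,\rd r+\lambda_2\,\rd|v|^2,\qquad(x,v)\in N .
\end{equation}
Here $\lambda_1,\lambda_2\in\R$, and each is zero unless the corresponding inequality in the definition of $N$ is an equality. The $u$- and $v$-components of \eqref{e59} say that $Q_au-v$ and $\sigma(s-u-S_av)-2\lambda_2\bar v$ vanish.

\begin{lem}\label{l55}
Take a sequence of points over $N$, with $t$ small and $|\sigma|=1$. Suppose that $F_a$ and $\sigma(s-u-S_av)-2\lambda_2\bar v$ are bounded, and that $Q_au-v\to0$. Then $u$ and $\lambda_2$ are bounded.
\end{lem}

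\begin{proof}
We have
\[
F_a=F+\langle s,v\rangle-\ha S_a(v,v)-\ha\langle u,v\rangle+\ha\langle u,Q_au-v\rangle,
\]
so $\langle u,v\rangle=O(1)+o(|u|)$. Pairing the second bounded quantity with $v$ gives $\lambda_2|v|^2=O(1)+o(|u|)$. Either $\lambda_2=0$ or $|v|^2=\epsilon_2$, so $\lambda_2=O(1)+o(|u|)$. Then $|u|=O(1)+O(|\lambda_2|)=O(1)+o(|u|)$.
\end{proof}

Once $u$ and $\zeta$ are bounded, so is $\lambda_1$. Thus the solutions of \eqref{e59} with $|F_a|\le1$, $|\zeta|\le1$ and $t$ in a small closed ball form a compact set.

For $t=0$ and $\zeta=0$, the solutions over the interior of $N$ lie in $M_0$. Those over $\partial N$ have $F_a\ne0$, by the choice of $\epsilon_1,\epsilon_2$, and hence $|F_a|>\delta$ for some fixed $0<\delta<1$. By compactness there is $\epsilon_3>0$ with the following property.
\begin{itemize}
\item[$(*)$] If $|t|,|\zeta|\le\epsilon_3$, every solution of \eqref{e59} with $|F_a|\le\delta$ lies over the interior of $N$, lies in the neighbourhood of Lemma \ref{l52}(b), and has $|F_a|<\delta/2$.
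\end{itemize}
Define
\[
D=\{\tau:\Re\tau\pm\Im\tau\in(-\delta,\delta]\},\qquad \cK=\cG\otimes\Z_{N\times B\times D}.
\]
Shrink $B$ so that $|t|\le\epsilon_3$, $|\eta_t|\le\epsilon_3/4$ on $N$, and $M_t$ lies in the interior of $N\times D$.

\begin{prop}\label{p56}
Let $\Re\sigma>0$ and $|\sigma|=1$.

{\bf(a)} Suppose that $\zeta\in T_x^*P$ has $|\zeta|\le\epsilon_3/2$, and that $\zeta+\Re(\sigma\,\rd\tau)$ lies in $\MS(\cK_t\otimes\cA)$ at $(x,v,\tau)$. Then this point is interior to $N\times D$. Also, there is $y=(x,v,u)$ in the neighbourhood of Lemma \ref{l52}(b) with $\tau=F_a$ and $\zeta+\Re(\sigma\,\rd F_a)=0$.

{\bf(b)} Restrict $\cK\otimes\cA$ to a real segment in $B$, with coordinate $p$. If $\Re(\sigma\,\rd\tau)+\nu\,\rd p$ lies in its microsupport, then $|\nu|\le C$, for a constant $C$.
\end{prop}

\begin{proof}
By (S2) we may ignore $\cA$. First omit the factor $\Z_D$, and suppose $|\tau|\le\delta$. By (S1), the microsupport of the constant sheaf on the part of $\Sigma_a$ over $N$ consists of covectors
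\[
\Re\sigma(\rd\tau-\rd F_a)+\lambda_1\,\rd r+\lambda_2\,\rd|v|^2,
\]
with $\tau=F_a$ whenever $\Re\sigma\ne0$. In case (b) there is a further term $-\Re(\sigma\,\partial F_a/\partial p)\,\rd p$.

Apply (S4). By Lemma \ref{l55}, the resulting sequence has a subsequence converging to a solution of \eqref{e59} with $F_a=\tau$. Property $(*)$ applies to this solution whenever $|\zeta|\le\epsilon_3$. In case (b), $\nu=-\Re(\sigma\,\partial F_a/\partial p)$ is bounded, as the set of solutions is compact. This proves the proposition over the interior of $D$.

On $\partial D$ we have $\delta/2<|\tau|\le\delta$. So by $(*)$, the microsupport of $\cG\otimes\Z_N$ contains no covector $\zeta+\Re(\sigma'\rd\tau)+\nu\,\rd p$ over $\partial D$ with $\Re\sigma'>0$ and $|\zeta|\le\epsilon_3|\sigma'|$.

The set $D$ is a product of two half-open intervals. So $\MS(\Z_D)$ consists of covectors $\Re(\sigma''\rd\tau)$ with $\Re\sigma''\le-|\sigma''|/\sqrt2$. Hence (S2) applies to the tensor product with $\Z_D$. If $\sigma=\sigma'+\sigma''$, then $\Re\sigma'>0$ and $|\sigma'|\ge1/\sqrt2$. So none of the covectors in (a) or (b) occurs over $\partial D$.
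\end{proof}

\begin{prop}\label{p57}
For every local system $\cA$, the complexes $\RG(\cK_t\otimes\cA)$ form a locally constant sheaf along any real segment in $B$.
\end{prop}

\begin{proof}
The support of $\cK$ is proper over $B$. So these complexes are the stalks of the direct image $\cF$ of $\cK\otimes\cA$ on the segment. Fix a point $p_0$ and radii $0<\ell<\ell'$ such that the interval $|p-p_0|\le\ell'$ lies in the segment. Put
\[
\psi_k=|p-p_0|+(\Re\tau+\delta)/k .
\]
If $k>\max(C,2\delta/\ell)$, then $\psi_k$ is smooth at the points of the support where $\ell\le\psi_k<\ell'$. By Proposition \ref{p56}(b), its differential avoids the microsupport there. By (S3), the sections over $\{\psi_k<\ell'\}$ and $\{\psi_k<\ell\}$ agree.

These sets increase with $k$ on the support. Letting $k\to\infty$, we find that $\cF$ has the same sections on the intervals $|p-p_0|<\ell'$ and $|p-p_0|<\ell$. Now $\cF$ is locally constant off a discrete set. Let one endpoint of such an interval cross a point of this set, from either side. This shows that $\cF$ is locally constant there too.
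\end{proof}

\subsection{Splitting along rays, and the end of the proof}

Let $Y=\C/i\epsilon\Z$ be a cylinder, with coordinate $w=w_1+iw_2$. For $c=c_1+ic_2\in Y$, let $R_c=c+[0,\infty)$.

\begin{lem}\label{l58}
Let $\Delta\subset Y$ have finitely many points in each strip of bounded width, and suppose that its points have pairwise distinct coordinates $c_1$ and pairwise distinct coordinates $c_2$. Let $\cF$ be a sheaf on $Y$ such that all covectors in $\MS(\cF)$ with positive $\rd w_1$-component lie over $\Delta$. Then the natural maps
\[
\prod_{c\in\Delta:\,c_1\ge b}\RG_{R_c}(Y,\cF)\to\RG_{w_1\ge b}(Y,\cF),\qquad
\RG_{R_c}(Y,\cF)\to\RG_{w_1\ge c_1}(\cF)_c
\]
are isomorphisms, for all $b\in\R$ and $c\in\Delta$.
\end{lem}

\begin{proof}
For a bounded lower semicontinuous function $g$ of $w_2$, let $Y_g$ be the open set $\{w_1<g(w_2)\}$. We claim:
\begin{itemize}
\item[$(\dagger)$] If $g\le g'$ and $Y_g\cap\Delta=Y_{g'}\cap\Delta$, then $\RG(Y_{g'},\cF)\cong\RG(Y_g,\cF)$.
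\end{itemize}
If $g<g'$ are smooth, this is (S3) for the function $(w_1-g)/(g'-g)$. In general, choose smooth $g_j<g_j'$ increasing to $g$ and $g'$. For large $j$ there is no point of $\Delta$ in $Y_{g_j'}\setminus Y_{g_j}$, and we pass to the limit.

Let $b<b'$. Remove from $Y_{b'}$ the disjoint rays $R_c$ with $b\le c_1<b'$. The result has the form $Y_g$, and contains the same points of $\Delta$ as $Y_b$. So $(\dagger)$ gives
\begin{equation}\label{e510}
\bigoplus_{b\le c_1<b'}\RG_{R_c}(Y_{b'},\cF)\cong\RG_{w_1\ge b}(Y_{b'},\cF).
\end{equation}

Next, $\RG_{R_c}(Y_{b'},\cF)$ is independent of $b'>c_1$. To compare two values of $b'$, use excision to replace $Y_{b'}$ by $Y_g$, where $g=b'$ on a short open interval about $c_2$ and $g=c_1$ elsewhere. If the interval is short enough, $(\dagger)$ applies both to the two sets $Y_g$ and to the two sets $Y_g\setminus R_c$.

Letting $b'\to\infty$ in \eqref{e510} gives the first isomorphism. For the second, take $b=c_1$ and let $b'$ decrease to $c_1$. The right side tends to the cohomology of $\RG_{w_1\ge c_1}(\cF)$ on the circle $w_1=c_1$. By (S3), this sheaf is supported at $c$ there.
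\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Fix a small $t$. Let $\eta'$ be a closed complex 1-form which equals $\eta_t$ near $M_t$, and is sufficiently close to $\eta_t$ on $N$. Then for $\Re\sigma>0$,
\begin{equation}\label{e511}
\Re\sigma(\rd\tau+\eta')\in\MS(\cK_t\otimes\cA)\quad\text{only at points of }M_t .
\end{equation}
To see this, note that Proposition \ref{p56}(a) gives a solution of \eqref{e59} with $\zeta=\Re(\sigma\eta')$ and $|F_a|\le\delta$. When $\eta'=\eta_t$, all such solutions lie in $M_t$, for every $|\sigma|=1$, by $(*)$ and Lemma \ref{l52}(b). By compactness, for $\eta'$ close to $\eta_t$ they lie in the fixed neighbourhood of $M_t$ on which $\eta'=\eta_t$. So they again lie in $M_t$.

\smallskip\noindent{\bf(a)} If $\theta_t=0$ then $\eta_t$ is exact. Let $\Phi:P^\circ\times V^*\times\C\to\C$ be a primitive of $\rd\tau+\eta_t$. It is constant on each of the finitely many components of $M_t$. Add to it a small function of $x$, locally constant near $M_t$, so that these constants have distinct real parts and distinct imaginary parts.

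The sheaf $\cF=R\Phi_*(\cK_t\otimes\cA)$ has compact support, so we may regard it as a sheaf on a wide cylinder. By \eqref{e511} and (S2), Lemma \ref{l58} applies with $\Delta=\Phi(M_t)$. By proper base change, \eqref{e511}, (S3) and Proposition \ref{p54},
\begin{equation}\label{e512}
\bigoplus_{c\in\Phi(M_t)}\RG_{w_1\ge c_1}(\cF)_c\cong\RG(M_t,\phi_t\otimes\cA).
\end{equation}
Here constructibility allows us to take $\cA$ outside the local cohomology. Taking $b\ll0$ in Lemma \ref{l58} gives $\RG(\cK_t\otimes\cA)\cong\RG(M_t,\phi_t\otimes\cA)$.

This applies in particular to $t=0$. With Proposition \ref{p57} it gives
\begin{equation}\label{e513}
\RG(M_0,\phi_0\otimes\cA)\cong\RG(\cK_t\otimes\cA)
\end{equation}
for \emph{all} small $t$ and all $\cA$. Part (a) follows.

\smallskip\noindent{\bf(b)} Let $\mathcal V\subset H^1(P^\circ,\Q)$ be the space of classes vanishing on $\Ker\theta_t$. Then $[\eta_t]\in\mathcal V\otimes\C$. By \eqref{e22}, a basis of $\mathcal V$ is represented by closed forms which vanish near $M_t$.

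Fix an irrational real number $\gamma$. Since $\Q(1+i\gamma)+\Q i$ is dense in $\C$, we can choose $\eta'$ satisfying \eqref{e511} with
\[
[\eta']=\epsilon\bigl((1+i\gamma)\xi+i\xi'\bigr),
\]
where $\epsilon>0$ and $\xi,\xi'\in\mathcal V$ are integral classes. Dividing $\epsilon$ by a positive integer multiplies $\xi$ by that integer.

Integrating $\rd\tau+\eta'$ gives a map $\Phi$ to the torus $\C/\epsilon((1+i\gamma)\Z+i\Z)$. The cylinder $Y=\C/i\epsilon\Z$ is an infinite cyclic cover of this torus. Let $\cF$ be the pullback of $R\Phi_*(\cK_t\otimes\cA)$ to $Y$, and let $\Delta$ be the preimage of $\Phi(M_t)$. Since $\gamma$ is irrational, a small perturbation of $\Phi$ as in (a) makes $\Delta$ satisfy the hypotheses of Lemma \ref{l58}.

Let $z$ act by the deck transformation which moves supports to the right. The isomorphisms of Lemma \ref{l58} commute with it. So with \eqref{e512} they give
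\begin{equation}\label{e514}
\varinjlim_{b\to-\infty}H^*_{w_1\ge b}(Y,\cF)\cong H^*(M_t,\phi_t\otimes\cA)((z)).
\end{equation}

The left side is the cohomology of $\cK_t\otimes\cA$ on the cover defined by $\xi$, with supports bounded on the left. Compute it using a finite triangulation adapted to $\cK_t$. Since the stalks of $\cK_t$ are perfect complexes, each simplex contributes its cochains with coefficients in Laurent series over $\cA$. So the left side is $H^*(\cK_t\otimes\cA((z))_{\pm\xi})$, and we absorb the sign into $\xi$. Now \eqref{e513}, applied to the local system $\cA((z))_\xi$, gives the isomorphism in (b).

All the maps used are natural in $\cA$, also for morphisms $\cA\to\cA[k]$ in the derived category of $P^\circ$. So they commute with cup products. If $\cA$ is a local system of $R$-modules, \eqref{e514} is obtained by inverting $z$ in an $R[z]$-linear isomorphism of $R[[z]]$-modules. Its target $H^*(M_t,\phi_t\otimes\cA)[[z]]$ is $z$-adically separated, so that isomorphism is $R[[z]]$-linear.
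\end{proof}

\section{The proofs of Theorems \ref{t2} and \ref{t3}}\label{s6}

\subsection{The proof of Theorem \ref{t2}}

We may take $B$ affine. Embed $M$ in $P\times B$, with $P$ a projective space. Let $\hat\Omega^\bullet$ be the de Rham complex of $P\times B$ over $B$, completed along $M$, and let
\[
F^2=\bigl(I^2\hat\cO\to I\hat\Omega^1\to\hat\Omega^2\to\cdots\bigr)\subset\hat\Omega^\bullet .
\]

\noindent{\bf Step 1.} Pantev, To\"en, Vaqui\'e and Vezzosi \cite[Th.s 2.5 \& 2.12]{PTVV} give the derived enhancement of $\fM$ a $(-1)$-shifted symplectic form over $B$. It is defined by integrating $\mathrm{ch}_2$ of the universal complex against $\Omega$.

Pull this form back to $M$. It becomes a class of degree 1 in the second step of the Hodge filtration on the completed derived de Rham complex of $M/B$. This complex has a filtered map to $\hat\Omega^\bullet$, with its infinitesimal filtration \cite[\S\S4--5]{Bh}. We obtain a class $\omega_M\in H^1(M,F^2)$.

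Pass to the analytic topology, over a small ball in $B$. Then $\omega_M$ is represented by closed forms $\beta_i\in I\hat\Omega^1$ and a cocycle $\hat q_{ij}\in I^2\hat\cO$, with $\beta_j-\beta_i=\rd\hat q_{ij}$.

\smallskip\noindent{\bf Step 2.} Up to a constant, the image of $\omega_M$ in $H^1(M,\hat\Omega^\bullet)$ is $\int_X\Omega\wedge\mathrm{ch}_2(\mathbb E)$. The de Rham class $\mathrm{ch}_2(\mathbb E)$ comes from the topological class in
\[
H^4(\cX\times_BM,\C)=\textstyle\bigoplus_aH^a(X_0,\C)\otimes H^{4-a}(M,\C).
\]
Integration against $\Omega$ is linear over classes from $M$. It kills $H^a(X_0,\C)$ for $a\ne3$, and takes $x\in H^3(X_0,\C)$ to the holomorphic function $\int\Omega_t\wedge x$.

So the image of $\omega_M$ is represented by a cocycle $c_{ij}$ with values in the constant sheaf $\cO(B)$, whose class at $t$ is a constant multiple of $\varpi_t\circ\mu$. After refining the cover, there are therefore $\hat f_i\in\hat\cO$ with
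\[
\beta_i=\rd\hat f_i,\qquad\hat q_{ij}=\hat f_j-\hat f_i+c_{ij}.
\]
Choose holomorphic $f_i\equiv\hat f_i$ modulo $I^3$. Then $\rd f_i$ has components in $I$, and \eqref{e21} holds.

\smallskip\noindent{\bf Step 3.} We show that near any $x\in M_t$, we can make $f_i$ into a chart by adding an element of $I^2$. This does not affect \eqref{e21}.

Put $W=I/\mathfrak m_xI$. Let $\partial:W\to T_x^*P$ be the differential, so that $\Ker\partial^{\mathsf T}=T_xM_t$ and $\Ker\partial=H^{-1}(\mathbb L_{M/B}|_x)$. The form $\rd f_i$ defines a map $b:T_xP\to W$. By Nakayama's lemma, $f_i$ is a chart near $x$ if $b$ is surjective.

The image of $\omega_M$ in the second graded piece of the filtration is its underlying 2-form. So the restriction $b:\Ker\partial^{\mathsf T}\to\Ker\partial$ is contraction with this 2-form. With $\mathbb L$ the cotangent complex of the derived stack over $B$, it factors as
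\[
T_xM_t\longrightarrow H^0(\mathbb L^\vee|_x)\longrightarrow H^{-1}(\mathbb L|_x)\longrightarrow H^{-1}(\mathbb L_{M/B}|_x).
\]
The first map is onto, as $M\to\fM$ is smooth. The second is an isomorphism, by nondegeneracy. The third is onto, as $\mathbb L$ is an obstruction theory for $\fM$ and $M\to\fM$ is smooth.

Adding an element of $I^2$ replaces $b$ by $b+Q\partial^{\mathsf T}$, where $Q\in S^2W$ is arbitrary. This leaves $b$ unchanged on $\Ker\partial^{\mathsf T}$. It adds an arbitrary symmetric map to the induced map
\[
T_xP/\Ker\partial^{\mathsf T}\cong(W/\Ker\partial)^*\longrightarrow W/\Ker\partial .
\]
A large multiple of a nondegenerate symmetric map makes this invertible. Then $b$ is surjective.

\smallskip\noindent{\bf Step 4.} On a fibre $M_t$, the d-critical structure of \cite[Th.~3.18]{BBBBJ} is the class modulo $I^2$ of a Hamiltonian for the symplectic form, normalized to vanish on $M_t^{\rm red}$. In other words, it is the normalized section of $\mathcal H^0(\hat\Omega^\bullet/F^2)$ with boundary $\omega_M$, up to a constant which we absorb into $\omega_M$. Such a section is unique, as $\mathcal H^0(\hat\Omega^\bullet)=\C$ on the fibre. The normalized $f_i$ also define such a section. This completes the proof.\qed

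\subsection{The proof of Theorem \ref{t3}}\label{s62}

First let $M$ be projective over $B$, and fix $0\in B'$. By Theorem \ref{t2}, the class $\theta_t$ factors through $\mu$. For small $t$, the map $\mu$ for $M_t$ is $\mu\circ\spe_*$, because both are defined by the universal sheaf on $\cX\times_BM$. So Corollary \ref{c1} with $\Gamma=\Gamma_{X_0}$ shows that $\HDT^k(M_t)$ is locally constant in $t$. This proves (a).

For (b), apply Corollary \ref{c1} with $\Gamma=\Pi_t$. By \eqref{e22}, the local system $\spe^*\Z(\Pi_t)$ is trivial. Since $\Z(\Pi_t)$ is flat over $\Z$, the formula follows.

Now let $M=\Mss$. Fix $n\gg0$, and put $l=h^0(E(n))$ for sheaves $E$ in $\Mss$. As in \cite[\S4.3]{HL}, we have $\Mss=[\mathcal Q/\GL_l]$, where $\mathcal Q$ is an open subscheme of a relative Quot scheme. It has a good quotient $\mathcal Q\to S$, with $S$ projective over $B$.

For $e\ge1$, let $M^{(e)}$ parametrize maps $\cO_{X_t}(-n)^{\oplus e}\to E$, with $E$ in $\Mss$, which are nonzero and factor through no proper subsheaf with the same reduced Hilbert polynomial as $E$. Thus $M^{(1)}=\Mstp$.

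We check that $M^{(e)}$ is the GIT quotient over $S$ of $\mathcal Q\times\Hom(\C^e,\C^l)$, for the determinant character. A one-parameter subgroup has a limit exactly when it comes from a filtration of $E$ by such subsheaves, with the framing in the part of nonnegative weight. For a framing as above, all weights must then be nonnegative. For any other framing there is such a filtration with weights $0$ and $-1$. So by King's criterion \cite{Ki}, the semistable points are the framings above, and they are stable. They have trivial stabilizers. Hence $M^{(e)}$ is projective over $B$.

Also $M^{(e)}$ is open in a vector bundle of rank $el$ over $\Mss$, so it is smooth over $\fM$. It contains all surjective maps $\C^e\to\C^l$. So its complement has codimension at least $e-l+1$ in every fibre of the bundle. The sheaves $\phi_t$ on the fibres of $\Mss$ are bounded below, uniformly in $t$. Hence for fixed $k$ and all large $e$, Theorem \ref{bg}(c) gives
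\begin{equation}\label{e61}
H^k\bigl((\Mss)_t,\phi_t\otimes\cA\bigr)\cong H^{k-el}\bigl(M^{(e)}_t,\phi_{M^{(e)}_t}\otimes\cA\bigr)
\end{equation}
for all $t$ and all local systems $\cA$ on $(\Mss)_t$. The local systems in Theorem \ref{t3} for $M^{(e)}$ are pulled back from those for $\Mss$. So both parts follow from the projective case.\qed

\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{ACGK} M. Abouzaid, S. Courte, S. Guillermou and T. Kragh, {\it Twisted generating functions and the nearby Lagrangian conjecture}, arXiv:2011.13178.

\bibitem{BBBBJ} O. Ben-Bassat, C. Brav, V. Bussi and D. Joyce, {\it A `Darboux theorem' for shifted symplectic structures on derived Artin stacks, with applications}, Geom. Topol. 19 (2015), 1287--1359.

\bibitem{Bh} B. Bhatt, {\it Completions and derived de Rham cohomology}, arXiv:1207.6193.

\bibitem{BBDJS} C. Brav, V. Bussi, D. Dupont, D. Joyce and B. Szendr\H oi, {\it Symmetries and stabilization for sheaves of vanishing cycles}, J. Singul. 11 (2015), 85--151.

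\bibitem{BDIKP} C. Bu, B. Davison, A. Ib\'a\~nez N\'u\~nez, T. Kinjo and T. P\u adurariu, {\it Cohomology of symmetric stacks}, arXiv:2502.04253.

\bibitem{DS} S. Donaldson and E. Segal, {\it Gauge theory in higher dimensions, II}, arXiv:0902.3239.

\bibitem{DM} L. van den Dries and C. Miller, {\it Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996), 497--540.

\bibitem{GS} S. Guillermou and P. Schapira, {\it Microlocal theory of sheaves and Tamarkin's non displaceability theorem}, arXiv:1106.1576.

\bibitem{HL} D. Huybrechts and M. Lehn, {\it The geometry of moduli spaces of sheaves}, second edition, Cambridge University Press, 2010.

\bibitem{Jo} D. Joyce, {\it A classical model for derived critical loci}, J. Differential Geom. 101 (2015), 289--367.

\bibitem{JS} D. Joyce and Y. Song, {\it A theory of generalized Donaldson--Thomas invariants}, Mem. Amer. Math. Soc. 217 (2012). arXiv:0810.5645.

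\bibitem{JU} D. Joyce and M. Upmeier, {\it Orientation data for moduli spaces of coherent sheaves over Calabi--Yau $3$-folds}, Adv. Math. 381 (2021), 107627.

\bibitem{KaSc} M. Kashiwara and P. Schapira, {\it Sheaves on manifolds}, Grundlehren Math. Wiss. 292, Springer, 1990.

\bibitem{KMP} S. Katz, D.R. Morrison and M.R. Plesser, {\it Enhanced gauge symmetry in type II string theory}, Nuclear Phys. B 477 (1996), 105--140.

\bibitem{KKPS} A.A. Khan, T. Kinjo, H. Park and P. Safronov, {\it Perverse pullbacks}, arXiv:2510.16563.

\bibitem{KL} Y.-H. Kiem and J. Li, {\it Categorification of Donaldson--Thomas invariants via perverse sheaves}, arXiv:1212.6444.

\bibitem{Ki} A.D. King, {\it Moduli of representations of finite-dimensional algebras}, Quart. J. Math. 45 (1994), 515--530.

\bibitem{KPS} T. Kinjo, H. Park and P. Safronov, {\it Cohomological Hall algebras for $3$-Calabi--Yau categories}, arXiv:2406.12838.

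\bibitem{KoSo} M. Kontsevich and Y. Soibelman, {\it Holomorphic Floer theory I: exponential integrals in finite and infinite dimensions}, arXiv:2402.07343.

\bibitem{LL} V. Lafforgue and S. Lysenko, {\it Geometric Weil representation: local field case}, Compos. Math. 145 (2009), 56--88.

\bibitem{No} S.P. Novikov, {\it Multivalued functions and functionals. An analogue of the Morse theory}, Soviet Math. Dokl. 24 (1981), 222--226.

\bibitem{PTVV} T. Pantev, B. To\"en, M. Vaqui\'e and G. Vezzosi, {\it Shifted symplectic structures}, Publ. Math. IH\'ES 117 (2013), 271--328.

\bibitem{Ph} F. Pham, {\it Vanishing homologies and the $n$ variable saddlepoint method}, Proc. Sympos. Pure Math. 40, Part 2 (1983), 319--333.

\bibitem{Ta} D. Tamarkin, {\it Microlocal condition for non-displaceability}, arXiv:0809.1584.

\end{thebibliography}
\end{document}
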